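# Polynomial mixing and a Poisson law for the Lévy transformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ling recently proved that the Lévy transformation of Brownian motion is exact. We prove that it mixes at a polynomial rate on Lipschitz functionals, and that it does not mix exponentially. We also prove that the near-zeros of the iterates at a fixed time converge to a Poisson process. This establishes a hitting-time property left open by Prokaj. The proofs make quantitative Malric's method of running the transformation backwards and steering with finitely many excursions.

## 1. Introduction

Let $B$ be a standard Brownian motion with local time $L$ at $0$. Its Lévy transform
$$TB=\int_0^\cdot \operatorname{sgn}(B_s)\,dB_s=|B|-L$$
is again a Brownian motion. Write $B^n=T^nB$ and
$$Z_n=\min_{0\le k<n}|B^k_1|,\qquad \tau(x)=\min\{k\ge0:|B^k_1|<x\}.$$

### Previous results

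The ergodicity of $T$ was a long-standing question [RY, DEY]. Dubins and Smorodinsky [DS] solved a discrete analogue. Malric proved that the zeros of the iterates are dense in time [M1] and that almost every orbit is dense in Wiener space [M2]; see also [BL].

Prokaj [P1] showed that $T$ is mixing if $\{nZ_n\}$ is tight, or equivalently if $\{x\tau(x)\}_{x<1}$ is tight. He left open whether this holds. He also showed that the weaker condition $\liminf Z_{n+1}/Z_n<1$ a.s. implies exactness [P1, P2].

The best result to date is due to Ling [L], who verified the weaker condition. Thus $T$ is exact, meaning that $\bigcap_n\sigma(B^n)$ is trivial. Ling's theorem is qualitative. To my knowledge, no rate of mixing was known, and Prokaj's tightness property remained open.

### New results

Put
$$\rho_n=\sup_F\big\|E[F(B)\mid B^n]-EF(B)\big\|_2,$$
where $F:C[0,1]\to\mathbb R$ ranges over functions that are $1$-Lipschitz for the uniform norm. Then
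$$|\operatorname{Cov}(F(B),G(B^n))|\le\rho_n\operatorname{Lip}(F)\|G\|_2$$
for every square-integrable functional $G$.

**Theorem 1.** There are constants $\alpha,c,C>0$ such that
$$c\,n^{-1}\le\rho_n\le C\,n^{-\alpha}\qquad(n\ge1).$$

**Theorem 2.** As $n\to\infty$, the point process $\sum_{k\ge0}\delta_{(k/n,\;nB^k_1)}$ converges in law to a Poisson process on $[0,\infty)\times\mathbb R$ with intensity $(2\pi)^{-1/2}\,dt\,dx$. In particular, for $y>0$,
$$\lim_{n\to\infty}P(nZ_n>y)=\lim_{x\downarrow0}P(x\tau(x)>y)=e^{-y\sqrt{2/\pi}}.$$

Theorem 1 also gives the time scale in Malric's density theorem.

**Corollary 3.** Let $\varphi$ belong to the Cameron–Martin space on $[0,1]$. Let $N_\varepsilon$ be the first $n$ with $\max_{[0,1]}|B^n-\varphi|<\varepsilon$. Almost surely,
$$\pi^2/8\le\liminf_{\varepsilon\to0}\varepsilon^2\log N_\varepsilon\le\limsup_{\varepsilon\to0}\varepsilon^2\log N_\varepsilon\le C.$$

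The exponent $\alpha$ obtained here is very small, and I do not determine the optimal one. The proofs use only classical facts about Brownian motion, so they also give a second proof of exactness.

### Method and credit

Malric's key idea [M2] is to *raise* a path: one builds a preimage under $T$ by choosing excursion signs, and steers it by prescribing finitely many of them. He uses the fact that this preserves null sets. Here we use the exact price, a factor $1/2$ for each prescribed sign, and compare it with the number of ways a backward orbit can evolve. Section 5 adapts his use of small excursions to adjust a neighbouring iterate.

The idea of cancelling a product of signs by reflecting at a well-isolated zero is Prokaj's [P1]. Records among the iterates, and changes of reference iterate by stationarity, also appear in [L]. The main new ingredients are the coding argument of Section 3 and the smoothing recursion of Section 5.

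Throughout, $c$ and $C$ are positive constants that may change from line to line, and $\operatorname{osc}_If=\max_If-\min_If$.

## 2. Raising a path

Extend $(B^k)$ to a stationary sequence indexed by $k\in\mathbb Z$, with $B^{k+1}=TB^k$. We call $k$ the *level*. We use two classical facts [RY, Chapters VI and XII].

**(A)** We have $|B^k_t|=B^{k+1}_t-\min_{[0,t]}B^{k+1}$ and $\sigma(|B^k|)=\sigma(B^{k+1})$. Given $B^{k+1}$, the excursion signs of $B^k$ are independent fair coins.

**(B)** Let $l\le k$. Suppose none of $B^l,\dots,B^{k-1}$ vanishes in the interior of an interval. Then on that interval $B^k=\text{const}+\eta B^l$, where $\eta=\prod_{l\le j<k}\operatorname{sgn}B^j$. We say that the two paths are *congruent* there.

Let $g_k$ be the last zero of $B^k$ before time $1$, and put
$$\sigma_k=\operatorname{sgn}B^k_1,\qquad H_k=\max_{[g_k,1]}|B^k|.$$
We call $H_k$ the *height* of level $k$. Almost surely this maximum is attained at a unique time $m_k\in(g_k,1)$, and $B^k$ takes both signs in every left neighbourhood of $g_k$.

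**Lemma 4.** The sign $\sigma_k$ is a fair coin independent of
$$\mathcal E_k=\sigma\big(|B^k|,\ (B^j_{\cdot\wedge g_k})_{j\le k}\big).$$

*Proof.* By (A), $\sigma_k$ is independent of $(|B^k|,B^k_{\cdot\wedge g_k})$. For $j<k$, the time $g_k$ is a function of $B^{j+1}$. By (A) again, the conditional law of $B^j_{\cdot\wedge g_k}$ given $B^{j+1}$ depends only on $B^{j+1}_{\cdot\wedge g_k}$. Hence the conditional law of $(B^j_{\cdot\wedge g_k})_{j<k}$ given $B^k$ depends only on $B^k_{\cdot\wedge g_k}$. ∎

For $l<k$, define the *escape* event
$$W(k,l)=\{g_j<g_k\text{ for all }l\le j<k\}\cap\Big\{\min_{l\le j<k}|B^j_{g_k}|\le H_k\Big\}.$$
On this event a lower level is within reach of zero at time $g_k$, but does not reach it by time $1$. The event depends only on the paths $|B^j|$ with $j\ge l$, so $W(k,l)\in\sigma(B^{l+1})$.

**Lemma 5.** $P\big(\bigcup_{l<k}W(k,l)\mid B^{k+1}\big)\le1/2$.

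*Proof.* Let $j<k$ be the largest level with $|B^j_{g_k}|\le H_k$, if there is one. It is $\mathcal E_k$-measurable. On the union, $j$ exists and none of $B^j,\dots,B^{k-1}$ vanishes on $[g_k,1]$. By (B), on that interval
$$B^j_t=B^j_{g_k}+\eta B^k_t,\qquad \eta=\prod_{j\le i<k}\operatorname{sgn}B^i_{g_k}.$$
Taking $t=m_k$ forces $\sigma_k=\eta\operatorname{sgn}B^j_{g_k}$. The right side is $\mathcal E_k$-measurable, so Lemma 4 applies. ∎

**Lemma 6.** If $l<k$ is the largest level below $k$ with $g_l\ge g_k$, then $g_l=m_k$.

*Proof.* By (B), $B^{l+1}$ and $B^k$ are congruent on $[g_k-\epsilon,1]$ for some $\epsilon>0$. By (A), $B^{l+1}$ attains its minimum over $[0,1]$ at $g_l$. So $B^k$ attains its maximum or its minimum over $[g_k-\epsilon,1]$ at $g_l\in[g_k,1]$. Since $B^k$ takes both signs just before $g_k$, this forces $g_l=m_k$. ∎

### Switches

Let $f$ be continuous on $[0,1]$. For $0<a\le\operatorname{osc}_{[0,1]}f$, put
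$$t_a=\sup\{t:\operatorname{osc}_{[t,1]}f\ge a\}.$$
Then $f(t_a)$ is either the maximum or the minimum of $f$ on $[t_a,1]$. We call this alternative the *side* of $a$.

The side is a left-continuous function of $a$, with finitely many jumps away from $0$. We call the jump points *switches*. Two values $a<b$ have the same side exactly when $[a,b)$ contains an even number of switches. Paths that are congruent on $[t,1]$ have the same switches below their oscillation on $[t,1]$.

Write $S^k[a,b)$ for the number of switches of $B^k$ in $[a,b)$, which is $0$ if $b\le a$. For $f=B^k$ we have $t_{H_k}=g_k$. In particular, $S^k[a,H_k)$ is a function of $|B^k|$.

**Lemma 7.** The switches of $B$ are the points below $\operatorname{osc}_{[0,1]}B$ of a Poisson process $\Pi$ on $(0,\infty)$ with intensity $da/a$.

*Proof.* Extend $u\mapsto B_{1-u}-B_1$ to a Brownian motion on $[0,\infty)$, and define $\Pi$ from its growing range in the same way. When the range first has length $a$, the motion is at one end of it. There is no switch in $[a,b)$ exactly when it moves outward by $b-a$ before moving inward by $a$. This has probability $a/b$, independently of the past. These avoidance probabilities determine the law of a simple point process. ∎

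**Lemma 8.** Let $k<l$, and suppose $g_j<g_k$ for all $k<j\le l$. Then
$$S^l[a,H_l)>S^k[a,H_k)\qquad\text{for }0<a\le H_k.$$

*Proof.* By (B), $B^l$ and $B^k$ are congruent on $[g_k,1]$, so they have the same switches below $H_k$. By Lemma 6, some level $j\in[k,l)$ has $g_j=m_l$. Hence $m_l\le g_k$, and
$$a^*:=\operatorname{osc}_{[m_l,1]}B^l\in[H_k,H_l).$$
For the path $B^l$ we have $t_{a^*}=m_l$ and $t_{H_l}=g_l$, so $a^*$ and $H_l$ have opposite sides. This gives an additional switch in $[a^*,H_l)$. ∎

## 3. Coding the backward orbit

Fix a base level $b$. A level $k\ge b$ is a *$b$-cut* if $g_k>g_j$ for all $b\le j<k$. In particular, $b$ is a $b$-cut.

For a $b$-cut $k$, the paths $B^k$ and $B^b$ are congruent on $[g_k,1]$. Hence $H_k=\operatorname{osc}_{[g_k,1]}B^b$, and the heights of successive cuts decrease strictly. The *side* of the cut is the side of $H_k$ for the path $B^b$.

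A level $k>b$ is *$b$-clean* if
$$\min_{b\le j<k}|B^j_{g_k}|>H_k.$$
A clean level is a cut. Indeed, until one of the levels in $[b,k)$ vanishes after $g_k$, they are all congruent to $B^k$, which moves by at most $H_k$ before time $1$.

**Lemma 9.** Let $l<k$ be $b$-cuts on the same side.

1. Either $k$ is $b$-clean or $W(k,l)$ occurs.
2. If $k$ is $b$-clean, then $H_l>2H_k$.

*Proof.* Put $d=|B^l_{g_k}|$. Since the sides agree, $B^b-B^b_{g_k}$ takes the values $-d$ and $H_k$, up to a common sign, at the times $g_l$ and $m_k$. Thus $H_l\ge d+H_k$, which gives (2).

For $b\le j<l$, the path $B^j$ is congruent to $B^b$ on $[g_l,1]$ and does not vanish there. So $|B^j_{g_k}|>\min(d,H_k)$. If $W(k,l)$ fails, then $|B^j_{g_k}|>H_k$ for all $l\le j<k$, and in particular $d>H_k$. Hence $k$ is clean. ∎

There are only two sides, so (2) implies
$$\#\{\text{clean levels with height in }[a,a']\}\le3\log(a'/a)+2.\tag{1}$$

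### Addresses

Let $k_0>k_1>\dots>k_N=b$ be all the $b$-cuts up to some $b$-cut $k_0$. The *address* of $b$ seen from $k_0$ is the word $(s_1,\dots,s_N)$, where
$$s_i=S^b[H_{k_{i-1}},H_{k_i})=S^{k_i}[H_{k_{i-1}},H_{k_i}).$$
The address determines $b$, because
$$k_i=\max\{l<k_{i-1}:\ S^l[H_{k_{i-1}},H_l)\le s_i\}.\tag{2}$$

To see this, let $k_i<l<k_{i-1}$. Since there is no cut between $k_i$ and $k_{i-1}$, we have $g_l\le g_{k_i}$. Equality is impossible, since Lemma 6 would then give a level in $[k_i,l)$ with last zero $m_l>g_{k_i}$. Lemma 8 now shows that $S^l[H_{k_{i-1}},H_l)>s_i$, which proves (2).

When the base is $0$, we omit it from the terminology. For a cut $k$, let

- $N(k)$ be the number of cuts in $[0,k)$;
- $Q(k)$ be the number of clean levels in $[1,k]$;
- $S(k)=S^0[H_k,H_0)$.

**Proposition 10.** The following random variable has finite mean:
$$\Xi=\sum_{k\text{ a cut}}H_k^{-0.99}\,(1.001)^{N(k)}\,(0.001)^{Q(k)}\,(2/5)^{S(k)}.$$

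By Lemma 7, $S(k)$ is about $\log(1/H_k)$. Since $\log(5/2)<0.99$, the proposition will force many cuts to be clean.

*Proof.* By stationarity we may move the top level to $0$ and sum over the base:
$$E\Xi=E\Big[H_0^{-0.99}\sum_{b\le0:\ 0\text{ is a }b\text{-cut}}(1.001)^{N}(0.001)^{Q}(2/5)^{s_1+\dots+s_N}\Big].\tag{3}$$
Here $(s_1,\dots,s_N)$ is the address of $b$ seen from $0$, and $Q$ counts the $b$-clean levels in $(b,0]$.

Fix a word $(s_1,\dots,s_N)$ of nonnegative integers. Set $k_0=0$ and define $k_1,\dots,k_N$ by (2), as long as the maxima exist. The only base that can have this address is $k_N$. Moreover, $\{k_i=l\}\in\sigma(B^{l+1})$.

Parse the word from the left into blocks. A block is either one even letter, or an odd letter followed by any letter. A single odd letter may remain at the end. To a block beginning with $s_{i+1}$, assign a pair of levels:

| Parities of the block | Pair |
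|---|---|
| even | $(k_i,k_{i+1})$ |
| odd, even | $(k_{i+1},k_{i+2})$ |
| odd, odd | $(k_i,k_{i+2})$ |

If there are $M$ blocks, this gives pairs $(p_j,q_j)$ with
$$0\ge p_1>q_1\ge p_2>q_2\ge\dots>q_M.$$
If the word is the address of a base, the two cuts in each pair are on the same side. Lemma 9 then gives
$$(0.001)^Q\le\prod_{j=1}^M\big(\mathbf 1_{W(p_j,q_j)}+0.001\big).$$

Set a factor equal to $0$ if its pair does not exist. The event $\{p_j=p\}$ belongs to $\sigma(B^{p+1})$. On this event the first $j-1$ factors are $\sigma(B^{p+1})$-measurable, because $q_{j-1}\ge p$. Apply Lemma 5 to the factors in turn, starting with the last. The conditional mean of the product given $B^1$ is then at most $(0.501)^M$.

The sums of $(2/5)^s$ over even $s$, odd $s$ and all $s\ge0$ are $25/21$, $10/21$ and $5/3$. So the total weight of all possible blocks is
$$\frac{25}{21}+\frac{10}{21}\cdot\frac53=\frac{125}{63}.$$
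Also $N\le2M+1$, and $H_0$ is $\sigma(B^1)$-measurable. Summing (3) over words gives
$$E\Xi\le C\,E[H_0^{-0.99}]\sum_{M\ge0}\Big(0.501\cdot1.001^2\cdot\frac{125}{63}\Big)^M.$$
The ratio is less than $0.997$. The expectation is finite because $H_0\ge|B_1|$. ∎

## 4. The rate of mixing

Let $(\mathcal F_t)$ be the filtration of $B=B^0$. Put
$$h^n_t=\prod_{0\le k<n}\operatorname{sgn}B^k_t,\qquad\text{so that}\qquad dB^n_t=h^n_t\,dB_t.$$

**Proposition 11.** There is $c_0>0$ such that, with $\delta=n^{-c_0}$, for all $n\ge1$ and $t>0$,
$$E\,\big|E[h^n_t\mid\mathcal F_{(1-\delta)t}\vee\sigma(B^n)]\big|\le Cn^{-c}.$$

*Proof.* By scaling, take $t=1$. Let $I$ be large, and put $r=e^{-I}$ and $\delta=e^{-I/10^4}$. We choose $I$ in terms of $n$ in Step 2. Let $\Omega_I$ be the event that:

- (a) $\Xi\le1/\delta$ and $H_0\le1/\delta$;
- (b) $\Pi[a,1/\delta)\le1.01\log(1/a)$ for all $a\le r$;
- (c) at most $I/12000$ of the segments $(e^{-10(i+1)},e^{-10i}]$, $0\le i<I/10$, contain no point of $\Pi$;
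- (d) $\operatorname{osc}_{[1-\delta,1]}B>\delta$.

Markov's inequality, Gaussian estimates, and Chernoff bounds for Poisson and binomial variables give $P(\Omega_I^c)\le Ce^{-cI}$.

**Step 1: there are few cuts.** On $\Omega_I$, consider a cut $k$ with $H_k>r$. We have $Q(k)\le4I$ by (1), and $S(k)\le1.01I$ by (b). Hence (a) gives
$$1.001^{N(k)}\le\delta^{-2}\,1000^{4I}\,(5/2)^{1.01I}.$$
So there is an absolute constant $K$ such that, on $\Omega_I$,
$$\text{at most }KI\text{ cuts have height}>r,\qquad\text{and}\qquad S^0[r,H_0)\le1.01I.\tag{4}$$

**Step 2: a small height occurs early.** Let $\nu=\min\{k\ge0:H_k\le r\}$. If finite, $\nu$ is a cut. Indeed, the largest cut $k\le\nu$ satisfies $H_k\le H_\nu$ by (B).

Suppose $\nu\ge n$. For $b\in[0,n)$, list the $b$-cuts below $n$ as $k_1>\dots>k_N=b$. Form an address as before, with $k_0=n$ and with $r$ in place of $H_{k_0}$. The proof of (2) is unchanged, so distinct bases have distinct addresses.

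If (4) holds for the base $b$, its address has length at most $KI$ and sum at most $1.01I$. Encoding each letter $s$ as $s$ zeros followed by a one shows that there are at most $2^{(K+2)I}$ such words. Thus
$$n\mathbf 1_{\{\nu\ge n\}}\le2^{(K+2)I}+\#\{b\in[0,n):\text{(4) fails for the base }b\}.$$
Choose $I=(\log n)/(K+2)$, which fixes $c_0$. Taking expectations and using stationarity,
$$P(\nu\ge n)\le n^{\log2-1}+P(\Omega_I^c)\le Cn^{-c}.$$

**Step 3: there are many separated clean cuts.** Work on $\Omega_I\cap\{\nu<n\}$. The term $k=\nu$ of $\Xi$, together with (a) and (b), gives
$$1000^{Q(\nu)}\ge\delta\,H_\nu^{-0.99+1.01\log(5/2)}\ge e^{0.06I}.$$
Discard $\nu$ and, using (1), the clean cuts of height greater than $\delta$. At least $I/150$ clean cuts remain. Their levels are below $n$, their heights lie in $(r,\delta]$, and by (d) they satisfy $g_k>1-\delta$.

By (1), each segment in (c) contains at most $40$ of these heights. So at least $I/12000$ segments contain both such a height and a point of $\Pi$. Choose one clean cut from every second such segment. This gives at least $I/24000$ clean cuts whose heights are pairwise separated by switches.

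For each chosen cut $k$, put
$$D_k=\{l\le k:\ l\text{ is a cut and }S^0[H_k,H_l)=0\}.$$
These sets are disjoint, and by (4) their total size is at most $KI$. Hence at least $I/48000$ of them have size at most $K'=48000K$.

**Step 4: cancellation.** Fix a set $\mathcal A\subset\{1,\dots,n-1\}$. For a cut $l\ge1$, put
$$d_l=\inf\Big\{t\ge g_l:|B^l_t|\ge\min_{0\le j<l}|B^j_{g_l}|\Big\}.$$
Thus $l$ is clean exactly when $d_l>1$.

Recursively in $k$, call a cut $k$ *selected* if $k\in\mathcal A$, $g_k>1-\delta$, and $d_l\le g_k$ for every selected $l<k$. Let $C_k$ be the event that $k$ is selected and clean. These events are disjoint, since nothing is selected after a selected clean cut.

The event that $k$ is clean belongs to $\mathcal E_k$. On it, each $g_l$ with $0\le l<k$ is the last zero of $B^l$ before $g_k$. So the selection up to level $k$ can be read from the paths stopped at $g_k$. Hence $C_k\in\mathcal E_k$.

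Let $Y$ be $\mathcal F_{1-\delta}\vee\sigma(B^n)$-measurable with $|Y|\le1$. On $C_k$, the variable $Y$ agrees with an $\mathcal E_k$-measurable one, and
$$h^n_1=\sigma_k\prod_{0\le j<k}\operatorname{sgn}B^j_{g_k}\prod_{k<j<n}\sigma_j.$$
Both products are $\mathcal E_k$-measurable. By Lemma 4, $E[Yh^n_1;C_k]=0$. Therefore
$$|E[Yh^n_1]|\le P(\text{no }C_k\text{ occurs}).\tag{5}$$

Suppose that no $C_k$ occurs, and that a cut $k$ chosen in Step 3 lies in $\mathcal A$. Then $k$ is not selected, so some selected $l<k$ has $d_l>g_k$. This $l$ is not clean, so $m_l\ge d_l>g_k$.

For every $a\in[H_k,H_l]$ we now have $g_l\le t_a\le g_k<m_l$. So on $[t_a,1]$, the path $|B^l|$ has its maximum at $m_l$ and its minimum at $t_a$. The side is therefore constant on $[H_k,H_l]$, and $l\in D_k$. We conclude that if $\mathcal A\cap D_k=\{k\}$ for some chosen $k$, then some $C_j$ occurs.

Average (5) over a uniformly random subset $\mathcal A$, independent of the paths. Given the paths, the events $\{\mathcal A\cap D_k=\{k\}\}$ are independent and have probability at least $2^{-|D_k|}$. Hence
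$$|E[Yh^n_1]|\le P(\Omega_I^c)+P(\nu\ge n)+(1-2^{-K'})^{I/48000}\le Cn^{-c}.\qquad∎$$

### Proof of Theorem 1

*Upper bound.* Let $F$ be $1$-Lipschitz. Let $F_m$ be its value on the linear interpolation of $B$ with mesh $1/m$. A fourth-moment bound on each interval gives $\|F(B)-F_m\|_2\le Cm^{-1/4}$.

The variable $F_m$ is a $1$-Lipschitz function of each of the $m$ increments. By the Clark–Ocone formula,
$$F_m=EF_m+\int_0^1\phi_t\,dB_t,\qquad \phi_t=E[\partial_iF_m\mid\mathcal F_t]\quad\text{for }t\in\Big(\frac{i-1}m,\frac im\Big).$$
So on each of these intervals $\phi$ is a martingale bounded by $1$.

Put $\bar\phi_t=E[\phi_t\mid\mathcal F_{(t-\delta)_+}]$, with $\delta$ as in Proposition 11. If $t-\delta$ and $t$ lie in the same interval, then $E(\phi_t-\bar\phi_t)^2=E\phi_t^2-E\phi_{t-\delta}^2$. Otherwise this quantity is at most $1$. It follows that
$$\int_0^1E(\phi_t-\bar\phi_t)^2\,dt\le2m\delta.$$

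Let $G$ be centred and $\sigma(B^n)$-measurable, with $\|G\|_2=1$. Write $G=\int_0^\infty\psi_t\,dB^n_t$, with $\psi$ predictable for $B^n$. Then
$$E[F_mG]=\int_0^1E[\phi_t\psi_th^n_t]\,dt.$$
Replacing $\phi$ by $\bar\phi$ costs at most $\sqrt{2m\delta}$. After this replacement, $h^n_t$ may be replaced by the conditional expectation in Proposition 11. That conditional expectation is bounded by $1$, so its $L^2$ norm is also at most $Cn^{-c}$. By Cauchy–Schwarz,
$$\rho_n\le Cm^{-1/4}+\sqrt{2m\delta}+Cn^{-c}.$$
Take $m=\lceil\delta^{-1/2}\rceil$.

*Lower bound.* Let $F(w)=\frac12|w(1)-w(1-u^2)|$. By (B), $F(B)=F(B^n)$ unless one of $B^0,\dots,B^{n-1}$ vanishes in $[1-u^2,1]$. By the arcsine law, this has probability at most $nu$. Hölder's inequality gives
$$\|F(B)-E[F(B)\mid B^n]\|_2\le\|F(B)-F(B^n)\|_2\le Cu(nu)^{1/4}.$$
The standard deviation of $F(B)$ is a constant multiple of $u$. Taking $u=\epsilon/n$ with a small fixed $\epsilon$ gives $\rho_n\ge c/n$. It also gives $\operatorname{Cov}(F(B),F(B^n))\ge c/n^2$, so exponential mixing fails even when both observables are Lipschitz. ∎

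### Proof of Corollary 3

The classical small-ball estimate is
$$\log P(\|B-\varphi\|_\infty<\varepsilon)\sim-\frac{\pi^2}{8\varepsilon^2}.$$
A union bound and Borel–Cantelli along $\varepsilon=1/j$ give the lower bound.

For the upper bound, take $F(w)=(\varepsilon-\|w-\varphi\|_\infty)_+$, so that $EF\ge e^{-C/\varepsilon^2}$ for small $\varepsilon$. We may assume $\alpha<1$. By Theorem 1, the variance of $n^{-1}\sum_{k<n}F(B^k)$ is at most $Cn^{-\alpha}$. Chebyshev's inequality gives $P(N_\varepsilon\ge n)\le Cn^{-\alpha}e^{C/\varepsilon^2}$, and Borel–Cantelli finishes the proof. ∎

## 5. The Poisson law

We show that, given the lower levels at time $1$, the law of $B^n_1$ is smooth on a scale much larger than $1/n$. In this section all levels are nonnegative.

The process $\mathbf B^n=(B^0,\dots,B^n)$ is strong Markov. Started from $x\in\mathbb R^{n+1}$, it is given by
$$X^0=x_0+B,\qquad X^{k+1}=x_{k+1}+\int_0^\cdot\operatorname{sgn}(X^k)\,dX^k.$$
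Each coordinate is a Brownian motion. Adding $v$ to $x_n$ adds $v$ to $X^n$ and changes nothing else. With $e_n$ the last coordinate vector, put
$$\omega_n(u)=\sup_{|v|\le u}d_{TV}(\mathbf B^n_1,\ \mathbf B^n_1+ve_n).$$
The function $\omega_n$ is subadditive, and $\omega_0(u)\le u$. By scaling, the corresponding quantity at time $t$ is $\omega_n(u/\sqrt t)$.

Suppose $|\Phi|\le1$, and $\Phi(x)=0$ unless one specified coordinate of $x$ lies in a Borel set $J$. Then $|E_x\Phi(X_{1/2})|\le C|J|$ for every $x$. The Markov property at time $1/2$ gives
$$|E\Phi(\mathbf B^n_1)-E\Phi(\mathbf B^n_1+ve_n)|\le C|J|\,\omega_n(|v|).\tag{6}$$

### Smoothing by local time

Let $\beta$ be a Brownian motion on $[0,1]$, with total local time $U$ at $0$. There are constants $A,p>0$ such that, on the event $\{\max|\beta|<A\}$, the pair $(\beta_1,U)$ has density at least $p$ on the square $[0,1]\times[1,2]$.

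To check this, recall that from a starting point $x$, the position $b$ and local time $l$ at time $t$ have density $q_t(|x|+|b|+l)$ on $\{l>0\}$, where
$$q_t(y)=y(2\pi t^3)^{-1/2}e^{-y^2/2t}.$$
For $x=0$ and $t=1$, this is bounded below on the square. At the hitting time of $\pm A$, the local time is exponential with mean $A$. The strong Markov property at that time shows that the density contributed by paths reaching $\pm A$ tends to $0$ as $A\to\infty$, uniformly on the square. Fix such $A$ and $p$.

**Lemma 12.** Let $0<\ell\le1/2$ and $0<\gamma,y\le\ell/2$. Then
$$\omega_{n+1}(u)\le\omega_n(y/\ell)+C\Big(\ell+\frac\gamma\ell+\frac u{\sqrt{\gamma\ell}}+\frac D{y\ell}\Big),$$
where
$$D=\sum_{k<n}\int_{\ell^2}^{1/2}P(|B^k_t|<A\gamma,\ |B^n_t|\le y)\,dt.$$

*Proof.* Call a time $t$ *free* if $|B^k_t|\ge A\gamma$ for all $k<n$. Let $\Lambda^v$ be the local time of $B^n$ at $v$ accumulated at free times in $[\ell^2,1/2]$.

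For $|v|\le y$, translating the last coordinate at time $\ell^2$ gives
$$P(\Lambda^0\le\ell)\le\omega_n(y/\ell)+P(\Lambda^v\le\ell).$$
The total local time of $B^n$ at $v$ during $[\ell^2,1/2]$ is at most $2\ell$ with probability at most $C\ell$. Now take $v$ uniform in $[-y,y]$. By the occupation formula, the part accumulated at times that are not free has mean at most $D/(2y)$. Therefore
$$P(\Lambda^0\le\ell)\le\omega_n(y/\ell)+C\ell+\frac D{2y\ell}.\tag{7}$$

Let $R_1$ be the first free zero of $B^n$, and let $R_{i+1}$ be the first free zero at or after $R_i+\gamma^2$. Keep only the indices with $R_i\le1/2$. Each rescaled piece
$$\beta^i_s=\gamma^{-1}B^n_{R_i+\gamma^2s},\qquad 0\le s\le1,$$
is a Brownian motion independent of the past at $R_i$. Let $U_i$ be its local time. The pieces cover all free zeros up to time $1/2$, so $\Lambda^0\le\gamma\sum_iU_i$.

Using extra randomness, *mark* each piece with probability $p$. Do this so that a marked piece satisfies $\max|\beta^i|<A$ and has $(\beta^i_1,U_i)$ uniform on $[0,1]\times[1,2]$. Let $M$ be the number of marked pieces.

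Complete the pieces to an infinite i.i.d. sequence, and apply Chebyshev's inequality to its first $\lfloor\ell/\gamma\rfloor$ terms. Since $EU_i=\sqrt{2/\pi}<1$, we get
$$P(\Lambda^0>\ell,\ M<c\ell/\gamma)\le C\gamma/\ell.\tag{8}$$

No lower level vanishes during a marked piece. By (B), the value of $\mathbf B^n$ at the end of the piece is determined by its value at the start and by $\beta^i_1$. It does not involve $U_i$. Condition on the marks and on the path of $\mathbf B^n$ outside the interiors of the marked pieces. By the strong Markov property, the marked $U_i$ remain independent and uniform on $[1,2]$.

Under this conditioning $\mathbf B^n_1$ is fixed, and Tanaka's formula gives
$$B^{n+1}_1=\text{const}-\gamma\sum_{i\text{ marked}}U_i.$$
A sum of $M$ such uniform variables has a unimodal density bounded by $C/\sqrt M$. So translating $B^{n+1}_1$ by at most $u$ costs at most $Cu/(\gamma\sqrt M)$ in conditional total variation. Combine this with (7) and (8). ∎

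**Proposition 13.** Let $a=1/500$. Then $\omega_k(u)\le Cu^c$ whenever $0<u<1$ and $k\le u^{-1-a}$.

*Proof.* We may assume $u$ is small. Taking $\gamma=u^2/\ell^3$ and $y=u'\ell$ in Lemma 12 gives
$$\omega_{n+1}(u)\le\omega_n(u')+C\Big(\ell+\frac{u^2}{\ell^4}+\frac D{u'\ell^2}\Big).\tag{9}$$

*A first bound.* Trivially $D\le Cn\gamma$. Fix $\theta\in(0,1)$ and suppose $n\le u^{-1+\theta}$. With $u'=u/2$ and $\ell=u^{\theta/6}$, (9) becomes
$$\omega_{n+1}(u)\le\omega_n(u/2)+Cu^{\theta/6}.$$
Iterating down to level $0$ gives
$$\omega_n(u)\le C_\theta u^{\theta/6}\qquad\text{for }n\le u^{-1+\theta}.\tag{10}$$

*A better bound on joint visits.* Let $z$ be small and $1\le i\le z^{-1/4}$. Apply (6), average over $|v|\le\sqrt z$, and use (10) with $\theta=1/2$. This yields
$$P(|B^0_1|\le z,\ |B^i_1|\le z)\le Cz^{3/2}+Cz\,\omega_i(\sqrt z)\le Cz^{25/24}.$$
Split $[0,n)$ into at most $n/j+1$ blocks of length at most $j=\lceil z^{-1/48}\rceil$. In each block, the number $V$ of levels with $|B^k_1|\le z$ satisfies $V\le1+\binom V2$. By stationarity,
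$$\sum_{k<n}P(|B^k_1|\le z,\ |B^n_1|\le z)\le\Big(\frac nj+1\Big)\big(z+Cj^2z^{25/24}\big)\le C\big(nz^{49/48}+z\big).\tag{11}$$

*The final step.* For large $n$, use (9) with $u=n^{-1+a}$, $u'=n^{-1-a}$ and $\ell=n^{-a}$. Then $\gamma=n^{-2+5a}$ and $y=n^{-1-2a}$.

Consider the event in the definition of $D$. Outside a set of probability $Ce^{-c\log^2n}$, it forces both $|B^k|$ and $|B^n|$ to be at most $y\log n$ at time $t-y^2$. Given the past at that time, the event $\{|B^k_t|<A\gamma\}$ has probability at most $C\gamma/y$. Apply (11) with $z=y\log n/\sqrt{t-y^2}$ and integrate over $t$. We obtain
$$D\le Cn^{1-1/50}\gamma,\qquad\text{so}\qquad \frac D{u'\ell^2}\le Cn^{8a-1/50}=Cn^{-2a}.$$
By (10) with $\theta=a/(1+a)$, we have $\omega_n(u')\le Cn^{-a/6}$. Hence
$$\omega_{n+1}(n^{-1+a})\le Cn^{-a/6}.$$
This proves the proposition for $u^{-1/2}<k\le u^{-1-a}$, since then $u\le(k-1)^{-1+a}$. For $k\le u^{-1/2}$, use (10). ∎

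### Proof of Theorem 2

Let $\mathcal G_k=\sigma(B^0_1,\dots,B^k_1)$, with $\mathcal G_{-1}$ trivial. For a bounded interval $J$, put
$$p_k(J)=\frac{P(B^k_1\in J\mid\mathcal G_{k-1})}{|J|}.$$
Let $Y$ be $\mathcal G_{k-1}$-measurable with $|Y|\le1$. By (6), the density of the signed measure $E[Y;B^k_1\in\cdot\,]$ changes by at most $C\omega_k(|v|)$, almost everywhere, under translation by $v$. Average over two intervals and take the supremum over $Y$. Proposition 13 gives
$$E|p_k(J)-p_k(J')|\le Cu^c\qquad\text{for }J,J'\subset[-u,u],\quad k\le u^{-1-a}.\tag{12}$$

Define the empirical density
$$A_N(u)=\frac1{2uN}\#\{k<N:|B^k_1|\le u\}.$$
By orthogonality of martingale differences,
$$E\Big|A_N(u)-\frac1N\sum_{k<N}p_k([-u,u])\Big|\le C(Nu)^{-1/2}.\tag{13}$$

Let $u$ be small and $v\in[u/2,u]$. For $u^{-1-a/2}\le N\le u^{-1-a}$, (12) and (13) imply
$$E|A_N(u)-A_N(v)|\le Cu^c.$$
By stationarity this extends to every $N\ge u^{-1-a/2}$: split $[0,N)$ into blocks whose lengths lie in the stated range.

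Put $u_N=N^{-1/(1+a/2)}$ and fix a small $u_0$. Summing over dyadic scales gives, for large $N$,
$$E|A_N(u_N)-A_N(u_0)|\le Cu_0^c.$$
Theorem 1 and scaling show that $T$ is ergodic. Hence $A_N(u_0)\to P(|B_1|\le u_0)/(2u_0)$ in $L^1$. Letting $N\to\infty$ and then $u_0\to0$, we get $A_N(u_N)\to(2\pi)^{-1/2}$ in $L^1$.

Apply (12) and (13) once more, with $N=\lceil nt\rceil$ and $u=u_N$. For every $t>0$ and every bounded interval $J$,
$$\sum_{k<nt}P(nB^k_1\in J\mid\mathcal G_{k-1})\longrightarrow\frac{t|J|}{\sqrt{2\pi}}\qquad\text{in }L^1.\tag{14}$$

The passage from (14) to a Poisson limit is a standard martingale argument. Let $f\ge0$ be a step function on $[0,\infty)\times\mathbb R$ with bounded support. Put
$$f_k=f(k/n,nB^k_1),\qquad \pi_k=E[1-e^{-f_k}\mid\mathcal G_{k-1}],\qquad \Theta=\frac1{\sqrt{2\pi}}\iint(1-e^{-f}).$$
By (14), $\sum_k\pi_k\to\Theta$ in probability. Also $\max_k\pi_k\to0$ in probability, because the limit in (14) is continuous in $t$.

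Consider the martingale $\prod_{j\le k}e^{-f_j}/(1-\pi_j)$. Stop it just before the first $k$ with $\pi_k>1/2$ or $\sum_{j\le k}\pi_j>\Theta+1$. The stopped martingale is uniformly bounded and has mean $1$, and the probability of stopping tends to $0$. Hence
$$E\exp\Big(-\sum_kf_k\Big)\longrightarrow e^{-\Theta}.$$
This is convergence of Laplace functionals to those of the stated Poisson process. The limits for $nZ_n$ and $x\tau(x)$ are its avoidance probabilities for rectangles of area $2y$. ∎
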